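\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremaa}{Theorem}
\renewcommand{\thetheoremaa}{\Alph{theoremaa}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}

\begin{document}

\title{Positivity and Curves of Bounded Degree}
\author{Claude}
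\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

According to Kleiman's criterion \cite{Kleiman}, the positivity of a
divisor on a projective variety is decided by its degrees on curves. The
criterion does not say how far one has to look for these curves. On the part
of the cone of curves where the canonical class is negative, Mori's theorem
\cite{Mori} gives an answer. Elsewhere the cone may be round, or may have
infinitely many extremal rays, and no general bound seems to have been
known.

The same difficulty attends the $s$-invariant of Cutkosky, Ein and
Lazarsfeld \cite{CEL}. Let $\JJ$ be an ideal sheaf on $\PP^n$, let $E$ be
the exceptional divisor of its blowing-up, and let $H$ be the hyperplane
class. Then $s(\JJ)$ is the least real number $s$ such that $sH-E$ is nef,
and it is proved in \cite{CEL} that
$s(\JJ)=\lim_p \operatorname{reg}(\JJ^p)/p$. That paper ends with the
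suggestion that the singly exponential bounds in the theory of polynomial
ideals are those explained by this invariant, the doubly exponential ones
being of an algebraic nature. But $s(\JJ)$ is itself a supremum over all
curves on the blowing-up, and it can be irrational. So one would like to
know how complicated a curve must be in order to see it.

Our purpose here is to answer this question, for arbitrary divisors on
arbitrary projective varieties. Over $\CC$, an accuracy $\eps$ in dimension
$n$ is always achieved by a curve of degree $O(\eps^{-(n-1)})$. The constant
is explicit and singly exponential in $n$, and the exponent $n-1$ cannot be
lowered.

To be more precise, let $X\subseteq\PP^N$ be an irreducible projective
variety of dimension $n\ge 2$, with arbitrary singularities, and denote by
$H$ its hyperplane class. Given a Cartier divisor $L$ on $X$, put
\[
\tau(L)\ =\ \inf_{C\subseteq X}\ \frac{(L\cdot C)}{\deg C}
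\ =\ \max\{\,t\in\RR \mid L-tH \text{ is nef}\,\}.
\]
We measure the size of $L$ by a positive integer $b$ such that $bH+L$ and
$bH-L$ are nef. Throughout, $\eps$ is a real number with $0<\eps\le1$.

\begin{theoremaa}\label{thmA}
Assume that $X$ is defined over $\CC$, and is cut out set-theoretically by
hypersurfaces of degree $D$. Then there is a curve $C\subseteq X$ with
\[
\frac{(L\cdot C)}{\deg C}\ \le\ \tau(L)+\eps
\qquad\text{and}\qquad
\deg C\ \le\ \deg X\cdot\Big(\frac{120\,nNDb^2}{\eps}\Big)^{n-1}.
\]
\end{theoremaa}

\noi In positive characteristic we prove a bound of the same shape, with
an exponent quadratic in $n$ (Theorem \ref{charp}).

The argument is uniform in the divisor, and so it describes the cone of
curves as a whole. Let $\Sigma\subseteq N_1(X)_\RR$ be the slice of
$\overline{NE}(X)$ consisting of the classes of degree one. Let
$\Sigma_t\subseteq\Sigma$ be the convex hull of the classes $[C]/\deg C$,
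where $C$ runs over the curves of degree $\le t$.

\begin{theoremaa}\label{thmB}
For every complex projective variety $X$ of dimension $n\ge2$, the
Hausdorff distance between $\Sigma_t$ and $\Sigma$ is $O(t^{-1/(n-1)})$ as
$t\to\infty$. For every $n\ge 2$ there is a non-singular $X$ of dimension
$n$ for which it is bounded below by a positive multiple of $t^{-1/(n-1)}$.
\end{theoremaa}

Returning to ideal sheaves, one finds that their asymptotic regularity is
visible on curves of singly exponential degree.

\begin{theoremaa}\label{thmC}
Let $\JJ$ be a non-zero proper ideal sheaf on $\PP^n$, $n\ge2$, such that
$\JJ(d)$ is globally generated. Then the blowing-up of $\JJ$ contains a
curve $\Gamma$ with $(H\cdot\Gamma)>0$ and
\[
(E\cdot\Gamma)\ \ge\ \big(s(\JJ)-\eps\big)(H\cdot\Gamma),
\]
whose image in $\PP^n$ has degree at most
\[
(d+1)^{n^2}\Big(\frac{36\,n^3(d+2)}{\eps}\Big)^{n-1}\ \text{ over }\CC,
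\qquad
\Big(\frac{28\,nd}{\eps}\Big)^{4n^2}\ \text{ in characteristic } p.
\]
\end{theoremaa}

The analogue of Kleiman's criterion for the pseudoeffective cone is the
duality theorem of Boucksom, Demailly, P\u aun and Peternell \cite{BDPP}
(see \cite{FL} for positive characteristic). This too can be made effective.
Write $\mu(L)=\max\{t\mid L-tH\text{ is pseudoeffective}\}$.

\begin{theoremaa}\label{thmD}
Assume that $X$ is normal, over an algebraically closed field of any
characteristic, and let $\kappa\ge0$ be an integer such that $\kappa H-K_X$
is big. Given any proper closed subset $Z\subset X$, there is a curve
$C\not\subseteq Z$ with
\[
\frac{(L\cdot C)}{\deg C}\le\mu(L)+\eps
\quad\text{and}\quad
\deg C\le\deg X\cdot\Big(\frac{2^{19}n^3b^3(\kappa+2n)}{\eps^3}\Big)^{n-1}.
\]
\end{theoremaa}

Let us indicate how Theorem \ref{thmA} relates to earlier work. By the
Nakai criterion of Campana and Peternell \cite{CP}, the class $L-\tau(L)H$
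has vanishing top self-intersection on some subvariety of $X$. Intersecting
that subvariety with ample divisors produces curves whose ratios tend to
$\tau(L)$, but there is no control over its degree. One can look for such a
subvariety by cutting down one dimension at a time, as in the work of Siu
and Demailly on Matsusaka's theorem \cite{Siu}, \cite{Demailly}. Then the
degree reached at one step enters the estimate for the next, and the outcome
is doubly exponential. We cut instead by log canonical centers, as in
\cite{AS} and \cite{Helmke}, but we do so intrinsically on the successive
centers, using Kawamata's subadjunction \cite{Kawamata} in the form given by
Fujino and Hashizume \cite{FH}. The new point is that the centers are all
chosen to contain one fixed negative curve. Nothing is known about the
degree of this curve, but its mere existence bounds the \emph{sum} of the
log canonical thresholds that occur. Hence the losses at the different steps
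do not compound.

The error $\eps$ cannot be dropped for real classes. In an example of
Lesieutre \cite{Lesieutre}, an $\RR$-divisor on a family of surfaces is nef
on the very general fibre and fails to be nef over countably many divisors
in the base, so its negative curves have unbounded degree. Whether a Cartier
divisor can behave like this in characteristic zero, and whether nefness is
decidable (cf.\ \cite{Yasuda}), are questions that we do not settle. Nor do
we claim that the exponent of $d$ in Theorem \ref{thmC}, the exponent in
Theorem \ref{thmD}, or those in positive characteristic are optimal.

We prove Theorem \ref{thmA} and the upper bound of Theorem \ref{thmB} in
\S1, and the lower bound in \S2. In \S3 we give an effective form of
Fujita's approximation theorem and deduce Theorem \ref{thmD}. Positive
characteristic is treated in \S4, and ideal sheaves in \S5.

\section{Curves near the boundary of the nef cone}

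This section contains the main argument. We begin with some conventions and
two elementary lemmas, which are valid in any characteristic.

Varieties and curves are reduced and irreducible. For real divisor classes
we write $\alpha\le\alpha'$ if $\alpha'-\alpha$ is nef, and
$\alpha\preceq\alpha'$ if it is pseudoeffective. Pull-backs are omitted from
the notation. If $V$ has dimension $v$ and is finite over $X$, then
$\deg V=(H^v)_V$. We use freely the properties of volumes in \cite[\S2.2]{PAG}, in
particular the inequality
\begin{equation}\label{siu}
\vol(P-Q)\ \ge\ (P^v)-v\,(P^{v-1}\cdot Q)\qquad (P,Q\text{ nef}).
\end{equation}
It shows that if $A$ is nef, $c\ge 0$, and $A-cH$ is not big, then
$(A^v)\le vc\,(A^{v-1}\cdot H)$. Recall also that if $A$ is nef and
$A\preceq cH$, then $(A^{v-1}\cdot H)\le c^{v-1}(H^v)$.

\begin{lemma}\label{bezout}
Let $\Lambda\le cH$ be a Cartier divisor on $V$, and let $W$ be an
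irreducible component of the common zero-locus of some sections of
$\Lambda$. Then $\deg W\le c^{\,v-\dim W}\deg V$.
\end{lemma}

\begin{proof}
If $W\ne V$, one of the sections is non-zero, and $W$ lies in a component
$V_1$ of its divisor. Then $\deg V_1\le c\deg V$, and we conclude by
induction on $V_1$.
\end{proof}

\begin{lemma}\label{pick}
Let $V'\to V$ be birational, and let $A$ be a big and globally generated
divisor on $V'$. Suppose that a class $\xi$ on $V$ satisfies
$(\xi\cdot A^{v-1})\le c\,(H\cdot A^{v-1})$. Then given a proper closed
subset $Z\subset V$, there is a curve $C\not\subseteq Z$ on $V$ with
$(\xi\cdot C)\le c\deg C$ and $\deg C\le(H\cdot A^{v-1})$.
\end{lemma}

\begin{proof}
The intersection of $v-1$ general members of $|A|$ is a non-zero effective
one-cycle with no component in the exceptional locus or lying over $Z$. The
image of at least one of its components has the required properties.
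\end{proof}

For the rest of this section we work over $\CC$. Choose $\kappa_0\ge0$ in
one of the following two ways:
\begin{itemize}
\item[(a).] $\kappa_0=ND$, where $X$ is cut out set-theoretically in degree $D$;
\item[(b).] $X$ is non-singular and $\kappa_0H-K_X$ is ample.
\end{itemize}
Fix a class $\xi\in N^1(X)_\RR$ which is nef but not ample, with $\xi\le H$.
We say that $\beta\ge 1$ is a \emph{rounding constant} for $\xi$ if for
every real $a\ge0$ there is a Cartier divisor $B$ such that $B-a\xi$ is
ample and $B-a\xi\le\beta H$. Fix such a $\beta$, and put
\[ \Theta\ =\ \kappa_0+2n+\beta. \]

\begin{theorem}\label{main}
There is a curve $C\subseteq X$ with
\[
(\xi\cdot C)\le\eps\deg C\qquad\text{and}\qquad
\deg C\le\deg X\cdot(12\,n\Theta/\eps)^{n-1}.
\]
\end{theorem}

Set $\eta=\eps/3n\le 1/6$ and $M=\xi-2\eta H$, so that $M\le H$. Since $\xi$
is not ample, $\xi-\eta H$ is not nef. Hence there is a curve
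$C_0\subseteq X$ with
\begin{equation}\label{negcurve}
(M\cdot C_0)\ <\ -\eta\deg C_0 .
\end{equation}

By a \emph{pair} $(V,\Delta)$ we mean a normal projective variety $V$ and an
effective $\RR$-divisor $\Delta$ such that $K_V+\Delta$ is $\RR$-Cartier. A
pair is \emph{klt along} a curve if it is klt at the generic point of the
curve. The next lemma describes one step of the cutting process.

\begin{lemma}\label{cut}
Let $(V,\Delta)$ be klt along a curve $\Gamma$, let $H$ be ample on $V$, and
let $G$ be an effective $\RR$-Cartier divisor whose support contains
$\Gamma$. Let $c>0$ be the log canonical threshold of $G$ at the generic
point of $\Gamma$, and let $W$ be minimal among the log canonical centers of
$(V,\Delta+cG)$ that contain $\Gamma$.
\begin{enumerate}
\item[(i).] The normalization $Z$ of $W$ carries a pair $(Z,\Delta_Z)$, klt
along every curve that maps onto $\Gamma$, such that
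\[ K_Z+\Delta_Z\ \equiv\ (K_V+\Delta+cG+H)|_Z. \]
\item[(ii).] For some $0<c'<c$ there is a pair $(V,\Delta')$ with
$K_V+\Delta'\equiv K_V+\Delta+c'G+H$ such that $W$ is an irreducible
component of its non-klt locus.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{FH} there is a resolution $p:Z'\to Z$ on which
\[ K_V+\Delta+cG\ \equiv\ K_{Z'}+B'+M', \]
where $M'$ is nef, $B'$ has simple normal crossing support, and $p_*B'$ is
effective. Moreover the components of $B'$ with coefficient $\ge1$ map into
the union of the non-lc locus and of the centers that do not contain $W$.
This union does not contain $\Gamma$. Indeed the pair is lc along $\Gamma$,
and where it is lc an intersection of centers is a union of centers
\cite[Theorem 9.1]{Fujino}; so by minimality every center containing
$\Gamma$ contains $W$. Now $M'+H$ is nef and big. It is therefore
$\RR$-linearly equivalent to a general ample $\RR$-divisor plus an
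arbitrarily small multiple of a fixed effective divisor. Adding such a
representative to $B'$ and pushing forward to $Z$ gives (i).

For (ii), choose $r\ge2$ such that $\mathcal I_W(rH)$ is globally generated,
and let $G'$ be $1/r$ times a general divisor in the corresponding linear
series. Put $\Delta'=\Delta+c'G+G'$. A divisorial valuation of log
discrepancy zero for $\Delta+cG$, centered on $W$, is positive on $G'$. So
$(V,\Delta')$ is not klt along $W$ when $c'$ is close to $c$. On the other
hand $(V,\Delta+c'G)$ is klt near the generic point of $W$, and by Bertini's
theorem so is $(V,\Delta')$ at the nearby points outside $W$.
\end{proof}

We apply this to pairs which are finite over $X$ and whose log canonical
class is a combination of $M$ and $H$.

\begin{lemma}\label{gg}
Let $(V,\Delta)$ be a pair, with $V$ finite over $X$ and
\[ K_V+\Delta\equiv aM+\kappa H,\qquad a\ge0,\quad\kappa\le\kappa_0+n-1. \]
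Write $\JJ(\Delta)$ for its multiplier ideal.
\begin{enumerate}
\item[(i).] There is a Cartier divisor $\Lambda\le aM+\Theta H$ such that
$\JJ(\Delta)\otimes\OO_V(\Lambda+B)$ is globally generated for every nef
Cartier divisor $B$.
\item[(ii).] If $(V,\Delta)$ is klt along a curve $\Gamma$ that maps onto
$C_0$, then $a\le\Theta/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=\dim V$. Choose $B_0$ with $B_0-a\xi$ ample and $\le\beta H$, and put
\[ \Lambda=B_0+\big(\lceil\kappa-2\eta a\rceil+v\big)H. \]
Then $\Lambda-aM\le(\beta+\kappa+1+v)H\le\Theta H$, and
$\Lambda+B-iH-(K_V+\Delta)$ is ample for $i\le v$. By Nadel vanishing the
sheaf in (i) is $0$-regular with respect to the ample and globally generated
divisor $H$. So it is globally generated.

In the situation of (ii) the ideal $\JJ(\Delta)$ is trivial at the generic
point of $\Gamma$. Hence some section of $\Lambda$ does not vanish on
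$\Gamma$, and (\ref{negcurve}) gives
$0\le(\Lambda\cdot\Gamma)\le(\Theta-a\eta)(H\cdot\Gamma)$.
\end{proof}

The following statement may be regarded as an effective Nakai criterion.

\begin{proposition}\label{nakai}
There is a pair $(V,\Delta)$ as in Lemma \ref{gg}, of some dimension
$v\ge1$, such that $M$ is not big on $V$, $a\le\Theta/\eta$, and
\[ \deg V\ \le\ \deg X\cdot(2\Theta/\eta)^{n-v}. \]
\end{proposition}

\begin{proof}
Call a pair $(V,\Delta)$ of dimension $v$ \emph{admissible} if
\begin{itemize}
\item $V$ is finite over $X$, and the pair is klt along a curve $\Gamma$
that maps onto $C_0$;
\item $K_V+\Delta\equiv aM+\kappa H$ with $a\ge0$ and $\kappa\le\kappa_0+n-v$;
\item $\deg V\le\deg X\cdot(2\Theta/\eta)^{n-v}$.
\end{itemize}
By Lemma \ref{gg}(ii), the first two conditions imply that
$a\le\Theta/\eta$.

We check first that admissible pairs exist. In case (b), or if $X=\PP^N$,
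take $V=X$ and a general $\Delta\equiv\kappa_0H-K_X$. Otherwise let $G$ be
$1/N$ times the sum of $N$ general hypersurfaces of degree $D$ containing
$X$, and apply Lemma \ref{cut} to $(\PP^N,0)$, $C_0$ and $G$. Since $G$ has
multiplicity $\ge1$ along $C_0$, one has $c\le N-1$. So $(\PP^N,cG)$ is klt
outside $X$ by Bertini's theorem, and $W\subseteq X$. The pair on the
normalization of $W$ has class $(cD-N)H$, and $cD-N\le\kappa_0$. By Nadel
vanishing, the multiplier ideal of the divisor $\Delta'$ of Lemma
\ref{cut}(ii) is generated by forms of degree $ND$. Thus $W$ is a component
of their common zero-locus in $X$, and Lemma \ref{bezout} gives
$\deg W\le\deg X\cdot(ND)^{n-\dim W}$. The pair is therefore admissible.

Now take an admissible pair of least dimension, and suppose that $M$ is big
on $V$. Choose an effective $\RR$-Cartier divisor $G\equiv M$. Its support
contains $\Gamma$ because $(M\cdot\Gamma)<0$; in particular $v\ge2$. Lemma
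\ref{cut}(i) yields a pair $(Z,\Delta_Z)$ of dimension $w<v$ and of class
$(a+c)M+(\kappa+1)H$. It satisfies the first two conditions for
admissibility, and hence $a+c\le\Theta/\eta$. Next apply Lemma \ref{gg}(i)
to the pair $(V,\Delta')$ of Lemma \ref{cut}(ii). It shows that $W$ is a
component of the common zero-locus of some sections of a divisor
\[ \Lambda\ \le\ (a+c')M+\Theta H\ \le\ (2\Theta/\eta)H. \]
By Lemma \ref{bezout}, $\deg Z=\deg W\le(2\Theta/\eta)^{v-w}\deg V$. So
$(Z,\Delta_Z)$ is admissible, contrary to the minimality of $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(V,\Delta)$ be as in the Proposition, and let $\Lambda$ be as in Lemma
\ref{gg}. Let $V'\to V$ be the blowing-up of $\JJ(\Delta)$, and write
$\JJ(\Delta)\cdot\OO_{V'}=\OO_{V'}(-R)$. Put $m=2\Theta/\eta$, and choose a
Cartier divisor $B$ such that $B-m\xi$ is ample and $\le\beta H$. Both
$\Lambda-R$ and
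\[ A\ =\ \Lambda+B-R \]
are globally generated. Hence $A-m\xi=(\Lambda-R)+(B-m\xi)$ is nef and big.
In particular $A$ is big, and
\[ m\,(\xi\cdot A^{v-1})\ \le\ (A^v). \]
In the other direction,
\begin{equation}\label{upper}
A\ \preceq\ aM+m\xi+(\Theta+\beta)H\ \le\ (a+m)M+3\eta m\,H,
\end{equation}
because $\Theta+\beta\le2\Theta=\eta m$. As $M$ is not big on $V$, neither
is $A-3\eta mH$. So (\ref{siu}) gives $(A^v)\le3v\eta m\,(H\cdot A^{v-1})$,
and therefore
\[ (\xi\cdot A^{v-1})\ \le\ 3n\eta\,(H\cdot A^{v-1})\ =\ \eps\,(H\cdot A^{v-1}). \]
The first inequality in (\ref{upper}) also shows that
$A\preceq(a+m+2\Theta)H\le(4\Theta/\eta)H$. Consequently
\[
(H\cdot A^{v-1})\ \le\ (4\Theta/\eta)^{v-1}\deg V\ \le\ \deg X\cdot(4\Theta/\eta)^{n-1}.
\]
Now apply Lemma \ref{pick}, and take the image of the curve in $X$. This
does not change the ratio $(\xi\cdot C)/\deg C$ and does not increase the
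degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $\tau=\tau(L)$, so that $|\tau|\le b$. The class $\xi=(L-\tau H)/2b$ is
nef, not ample, and $\le H$. Given $a\ge0$, set $x=a/2b$ and
$B=\lceil x\rceil L+(\lceil-x\tau\rceil+b+1)H$. This shows that $\beta=2b+2$
is a rounding constant. Then $\Theta=ND+2n+2b+2\le5NDb$, and it remains to
apply Theorem \ref{main} with $\eps/2b$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thmB}]
Let $L_1,\dots,L_\rho$ be Cartier divisors forming a basis of $N^1(X)_\RR$,
and choose positive integers $b_i$ with $-b_iH\le L_i\le b_iH$. By rounding
up coefficients in this basis and adding $(1+\sum b_i)H$, one sees that
$\beta=1+2\sum b_i$ is a rounding constant for every class at once. Now let
$\zeta$ be any class with $-\frac12H\le\zeta\le\frac12H$, and let $\tau$ be
its minimum on $\Sigma$. Theorem \ref{main} applies to $\xi=\zeta-\tau H$,
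and gives
\[
\min_{\Sigma_t}\zeta\ \le\ \min_{\Sigma}\zeta+\eps
\qquad\text{for } t\ge\deg X\cdot(12\,n\Theta/\eps)^{n-1}.
\]
These classes $\zeta$ form a neighborhood of the origin, and
$\Sigma_t\subseteq\Sigma$ are compact and convex. So the Hausdorff distance
between them is at most a constant times $\eps$.
\end{proof}

\section{Sharpness of the exponent}

We show next that the rate just obtained is attained. The varieties are
those of Mumford's example and its generalization by Subramanian
\cite{Sub}, namely projective bundles attached to unitary representations.
The stability of symmetric powers used there has to be made uniform, and
this is what a spectral gap provides.

Fix $n\ge2$, and choose $g_1,\dots,g_\ell\in SU(n)$, $\ell\ge 2$, with
algebraic entries and generating a dense subgroup. Bourgain and Gamburd
\cite[Theorem 1]{BG} prove that the operator $\sum(g_j+g_j^{-1})$ has a
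spectral gap on $L^2(SU(n))$. By the Peter--Weyl theorem, it follows that
there is a constant $c_1>0$ such that
\begin{equation}\label{gap}
\sum_j\|g_ju-u\|^2\ \ge\ c_1\|u\|^2
\end{equation}
for every vector $u$ in a finite-dimensional unitary representation $U$ of
$SU(n)$ without non-zero invariants.

Let $T$ be a non-singular projective curve of genus $\ell$. Its fundamental
group maps onto a free group of rank $\ell$, so there is a homomorphism
$\pi_1(T)\to SU(n)$ sending suitable elements $\gamma_j$ to the $g_j$. Let
$\VV$ be the associated flat bundle of rank $n$.

\begin{lemma}\label{stable}
There is a constant $c_2>0$ with the following property. If $k\ge1$, and
$\QQQ$ is a quotient bundle of $\Sym^k\VV$ of rank
$r\le\frac12\operatorname{rk}\Sym^k\VV$, then $\deg\QQQ\ge c_2r$.
\end{lemma}

\begin{proof}
Fix a metric on $T$. We claim that there is a constant $c$ such that
\begin{equation}\label{poincare}
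\int_T\|f\|^2\ \le\ c\int_T\|df\|^2
\end{equation}
for every $U$ as in (\ref{gap}) and every smooth equivariant map $f$ from
the universal cover $\widetilde T$ to $U$. To see this, choose a connected,
relatively compact, smoothly bounded domain $\Omega\subset\widetilde T$
containing a fundamental domain $\Omega_0$ and its translates
$\gamma_j\Omega_0$. Let $u$ be the mean of $f$ over $\Omega$. The Poincar\'e
inequality, applied to each coordinate, bounds $\int_\Omega\|f-u\|^2$ by a
multiple of $\int_T\|df\|^2$ that is independent of $U$. For
$x\in\Omega_0$ one has
\[ \|g_ju-u\|\ \le\ \|f(x)-u\|+\|f(\gamma_jx)-u\|. \]
Squaring, integrating over $\Omega_0$ and using (\ref{gap}), we get a bound
of the same kind for $\|u\|^2$. This proves (\ref{poincare}).

Now take for $U$ the traceless endomorphisms of $\Sym^k\CC^n$, with the
Hilbert--Schmidt norm. By Schur's lemma $U$ has no invariants. Let
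$r_0=\operatorname{rk}\Sym^k\VV$, and let $\Pi$ be the orthogonal projection
onto the complement of the kernel of $\Sym^k\VV\to\QQQ$. Then
$f=\Pi-(r/r_0)\,\mathrm{Id}$ satisfies $\|f\|^2=r(1-r/r_0)\ge r/2$ at every
point. Since $\Sym^k\VV$ is unitary flat, the Chern--Weil formula expresses
$\deg\QQQ$ as a universal positive multiple of $\int_T\|df\|^2$. So the
assertion follows from (\ref{poincare}).
\end{proof}

Let $X=\PP(\VV)$ be the bundle of one-dimensional quotients, a non-singular
variety of dimension $n$. Its tautological class $\xi$ is nef and has
$(\xi^n)=0$. Fix a very ample divisor $H$ on $X$.

\begin{proposition}\label{lower}
There is a constant $c>0$ such that every curve $C\subset X$ satisfies
\[ \frac{(\xi\cdot C)}{\deg C}\ \ge\ c\,(\deg C)^{-1/(n-1)}. \]
\end{proposition}

\noi The minimum of $\xi$ on $\Sigma$ is zero, so this completes the proof
of Theorem \ref{thmB}.

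\begin{proof}
One has $H\equiv x\xi+y\Phi$ with $x,y>0$, where $\Phi$ is the class of a
fibre of $X\to T$. For curves in fibres the ratio in question is $1/x$. So
assume that the normalization of $C$ maps to $T$ by a covering $f$ of degree
$m$. Let $\mathcal N$ be the tautological quotient of $f^*\VV$, which has
degree $h=(\xi\cdot C)$.

Let $k\ge1$ be the least integer with $\binom{k+n-1}{n-1}\ge2m$. Then
$k\le c_3m^{1/(n-1)}$, where $c_3$ depends only on $n$. The image $\QQQ$ of
$\Sym^k\VV\to f_*\mathcal N^{\otimes k}$ is non-zero and has rank $\le m$.
By Lemma \ref{stable}, the first step $\QQQ'$ of its Harder--Narasimhan
filtration has slope $\ge c_2$. The bundle $f^*\QQQ'$ is semistable of slope
$\ge c_2m$, and it admits a non-zero map to $\mathcal N^{\otimes k}$. Hence
$kh\ge c_2m$, and
\[ h/m\ \ge\ (c_2/c_3)\,m^{-1/(n-1)}. \]
Since $\deg C=xh+ym\ge ym$, the Proposition follows.
\end{proof}

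\begin{remark} \textbf{(The $\mathbf s$-invariant on a general variety).}
Take $G\in|lH-\xi|$ with $l\gg0$, and put $\JJ=\OO_X(-G)$. In the notation
of \cite{CEL} one has $s_H(\JJ)=l$, and a curve computing this number to
within $\eps$ must have degree at least $(c/\eps)^{n-1}$. \qed
\end{remark}

\section{Fujita approximation and moving curves}

In this section $V$ is a projective variety of dimension $v$ over an
algebraically closed field, and $H$ is very ample on $V$. We first bound the
level at which Fujita's approximation of a big divisor can be achieved.
Non-effective statements of this kind are in \cite{DEL} and \cite{Takagi},
and the use of the trace of Frobenius in place of vanishing theorems is
familiar from \cite{Keeler} and \cite{Mustata}.

Fix an integer $\kappa\ge0$, and assume that one of the following holds:
\begin{itemize}
\item[(I).] $V$ is normal and $\kappa H-K_V$ is big, i.e.\ some positive
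multiple of it is linearly equivalent to $H$ plus an effective divisor;
\item[(II).] the characteristic is $p>0$, and for all large $q=p^e$ there is
a non-zero $\OO_V$-linear map $\varphi:F^e_*\OO_V(-\kappa qH)\to\OO_V$.
\end{itemize}
In characteristic $p$, (I) implies (II). Indeed by duality such maps
correspond to sections of $(q-1)(\kappa H-K_V)+\kappa H$.

\begin{proposition}\label{fujita}
Let $\LL$ be a big Cartier divisor on $V$. Then
\begin{equation}\label{h0}
h^0\big(V,\LL+(\kappa+v)H\big)\ \ge\ \vol(\LL)/v!\,.
\end{equation}
Moreover on some birational model $V'\to V$ one can write
$\LL+(\kappa+2v)H$ as the sum of an effective divisor and a globally
generated divisor $A$ with $(A^v)\ge\vol(\LL)$.
\end{proposition}

\begin{proof}
Suppose first that the characteristic is $p$, and let $K$ be the function
field of $V$. Choose sections $x_0,\dots,x_v$ of $H$ such that the $x_i/x_0$
form a separating transcendence basis of $K$. For
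$\alpha\in\{0,\dots,q-1\}^v$ put
\[ m_\alpha=x_0^{vq-|\alpha|}x_1^{\alpha_1}\cdots x_v^{\alpha_v}\ \in\ H^0(V,vqH). \]
The $q^v$ functions $m_\alpha/x_0^{vq}$ form a basis of $K$ over $K^q$.
Twisting $\varphi$ gives a map
\begin{equation}\label{trace}
H^0(V,q\LL)\lra H^0\big(V,\LL+(\kappa+v)H\big)^{\oplus q^v},\qquad
\sigma\mapsto\big(\varphi(\sigma m_\alpha)\big)_\alpha .
\end{equation}
It is injective, because for $\sigma\ne0$ the sections $\sigma m_\alpha$
span the generic fibre of the source of $\varphi$. It is also semilinear
over the ground field, which is perfect. Compare dimensions and let
$q\to\infty$. Since the volume is a limit \cite{Takagi}, we obtain
(\ref{h0}).

Let $V'$ be the blowing-up of the base ideal of $|\LL+(\kappa+v)H|$. Let
$A_0$ be the moving part of this linear series, and put $A=A_0+vH$. Then
$h^0(V',A_0)\ge\vol(\LL)/v!$ by (\ref{h0}). The map
\[
H^0(V',A_0)^{\oplus q^v}\lra H^0(V',qA),\qquad
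(\sigma_\alpha)\mapsto\textstyle\sum\sigma_\alpha^qm_\alpha
\]
is semilinear and injective. As $A$ is nef, letting $q\to\infty$ gives
\begin{equation}\label{h0upper}
h^0(V',A_0)\ \le\ (A^v)/v!\,,
\end{equation}
and the second assertion follows.

In characteristic zero it is enough to verify (\ref{h0}) and
(\ref{h0upper}). Spread out all the data over a finitely generated
$\mathbf Z$-algebra, including the linear equivalence in (I). On the
geometric fibre over a general closed point, hypothesis (I) still holds, and
the two dimensions $h^0$ and the number $(A^v)$ are unchanged. By
semicontinuity $\vol(\LL)$ can only increase. So both inequalities follow
from the case already treated.
\end{proof}

Theorem \ref{thmD} is the case (I) of the next result. The proof is a
quantitative variant of the orthogonality estimate of \cite{BDPP}.

\begin{theorem}\label{bdpp}
Assume \textup{(I)} or \textup{(II)}, and let $v\ge2$ and $k=\kappa+2v$.
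Let $L$ be a Cartier divisor with $-bH\le L\le bH$, and put $\mu=\mu(L)$.
Given a proper closed subset $Z\subset V$, there is a curve
$C\not\subseteq Z$ with
\[
(L\cdot C)\le(\mu+\eps)\deg C\quad\text{and}\quad
\deg C\le\deg V\cdot\big(2^{19}v^3b^3k/\eps^3\big)^{v-1}.
\]
\end{theorem}

\begin{proof}
Put
\[
\eta=\frac{\eps}{16v},\quad
m=\Big\lceil\frac{2^{17}v^3b^2k}{\eps^3}\Big\rceil,\quad
j=\lfloor m(\mu-\eta)\rfloor,\quad h=m\mu-j,\quad t=\frac kh .
\]
Then $h\ge m\eta$, $h+k\le2m\eta\le mb$, and $t\le\eps^2/(2^{13}v^2b^2)$.
Let $\LL=mL-jH$ and $\Xi=\LL+kH$. The class $\LL-hH=m(L-\mu H)$ is
pseudoeffective but not big. Hence $\LL$ is big, and
\begin{equation}\label{growth}
\vol(\LL+ikH)\ \le\ (1+it)^v\vol(\LL)\qquad(i\ge0).
\end{equation}
Since $|\mu|\le b$, one also has $-gH\le\Xi\le gH$, where $g=3mb$.

Let $A\preceq\Xi$ be the divisor given by Proposition \ref{fujita}, and put
$a_i=(A^{v-i}\cdot H^i)$, so that $a_0\ge\vol(\LL)$. We will use repeatedly
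that $(1+x)^r\le1+2rx$ for $0\le rx\le1$. By (\ref{growth}),
\[ a_0+vk\,a_1\ \le\ \vol(A+kH)\ \le\ (1+2t)^va_0\ \le\ (1+4vt)\,a_0, \]
so $a_1\le4a_0/h$. On the other hand $A-(h+k)H$ is not big, so
$a_0\le v(h+k)a_1$ by (\ref{siu}). Put $\lambda=ga_1/a_0$. Then
$\lambda\le4g/h\le192\,vb/\eps$, and hence $2vt\lambda\le1$.

We now estimate the volume of $A+t\Xi$ in two ways. Since $A\preceq\Xi$, it
is at most $(1+t)^{2v}a_0\le(1+4vt)a_0$ by (\ref{growth}). For a lower
bound, apply (\ref{siu}) to the nef classes $P=A+t(\Xi+gH)$ and $Q=tgH$. One
has
\[ (P^v)\ \ge\ a_0+vt\,(\Xi\cdot A^{v-1})+vtg\,a_1 . \]
Moreover $P\le A+2tgH$, and the Khovanskii--Teissier inequalities give
$a_{i+1}\le a_1(a_1/a_0)^i$. Therefore
\[ (P^{v-1}\cdot H)\ \le\ (1+2t\lambda)^{v-1}a_1\ \le\ (1+4vt\lambda)\,a_1 . \]
Comparing the two estimates and dividing by $vt$, we find
\[
(\Xi\cdot A^{v-1})\ \le\ 4a_0+4vt\lambda g\,a_1
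\ \le\ \Big(4v(h+k)+\frac{16\,vkg^2}{h^2}\Big)a_1 .
\]
The first term in parentheses is at most $8vm\eta=\eps m/2$. The second is
at most $144\,vkb^2/\eta^2$, which is also $\le\eps m/2$. Since
$mL=\Xi+(j-k)H$ and $j\le m\mu$, it follows that
$(L\cdot A^{v-1})\le(\mu+\eps)a_1$. Finally $A\preceq gH$, so
$a_1\le g^{v-1}\deg V$, and $g\le2^{19}v^3b^3k/\eps^3$. We conclude by Lemma
\ref{pick}.
\end{proof}

\section{Positive characteristic}

Subadjunction is not available in characteristic $p$, and we replace the
centers of \S1 by components of zero-loci of forms. Doubly exponential
growth is avoided by keeping track of the degrees of the equations of a
subvariety rather than of its degree. This device is well known from zero
estimates in transcendence theory (cf.\ \cite{ChP}).

\begin{theorem}\label{charp}
Let $X$, $L$, $b$ and $D$ be as in Theorem \ref{thmA}, but over an
algebraically closed field of characteristic $p>0$. Then there is a curve
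$C\subseteq X$ with $(L\cdot C)\le(\tau(L)+\eps)\deg C$ and
\[ \deg C\ \le\ \deg X\cdot D^{n-1}\cdot(64\,bN/\eps)^{(n+3)(n-1)}. \]
\end{theorem}

We may assume that $X\ne\PP^N$. Put $t=\tau(L)+\eps/2$ and $M=L-tH$, so that
$M\le3bH$. Fix a curve $C_0\subseteq X$ with
$(M\cdot C_0)<-\frac\eps4\deg C_0$.

\begin{lemma}\label{fedder}
Let $V\subseteq X$ be an irreducible component of the common zero-locus in
$\PP^N$ of some forms of degree $D'$.
\begin{enumerate}
\item[(i).] Condition \textup{(II)} holds on $V$ with $\kappa=ND'$, and
$\varphi$ is induced by a map
$\widetilde\varphi:F^e_*\OO_{\PP^N}(-\kappa q)\to\OO_{\PP^N}$.
\item[(ii).] If $C_0\subseteq V$ and $M$ is big on $V$, then there is a form
of degree at most $31\,b\kappa/\eps$ that vanishes on $C_0$ but not on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the polynomial ring, and let $I\subset S$ be the ideal of $V$, of
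height $c\le N$. Choose $f_1,\dots,f_c\in I$ of degree $D'$ forming a system
of parameters of $S_I$, and choose $r$ with
$I^rS_I\subseteq(f_1,\dots,f_c)S_I$. Since Frobenius is flat, the Frobenius
power $I^{[q]}$ is $I$-primary. Let $u_0$ be a monomial in the $f_i$ of
largest degree such that $u_0\notin I^{[q]}$. Its exponents are less than
$q$, and $I^ru_0\subseteq I^{[q]}$. Multiplying $u_0$ by fewer than $r$
generators of $I$, we get a form $u$ with
\[ u\notin I^{[q]},\qquad uI\subseteq I^{[q]},\qquad\deg u\le cD'q+O(1). \]
For large $q$ we may multiply $u$ by a power of a linear form not in $I$ so
that $\deg u=\kappa q+(N+1)(q-1)$. Let $\widetilde\varphi$ be multiplication
by $u$ followed by the trace
$F^e_*\OO_{\PP^N}\big((N+1)(q-1)\big)\to\OO_{\PP^N}$. By Fedder's lemma
\cite{Fedder}, the two conditions on $u$ say that $\widetilde\varphi$
induces a map on $V$, and that this map is non-zero. This proves (i).

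For (ii), let $v=\dim V$, and note that $v+1\le N\le\kappa$. Put
\[ m=\lceil8\kappa/\eps\rceil,\qquad \LL=mL-\lfloor mt\rfloor H,\qquad l=3bm+2. \]
Then $\LL$ is big on $V$, and $lH-\LL$ is ample. By (\ref{h0}) there is a
non-zero section $g$ of $lH-\LL+(\kappa+v)H$ on $V$. For large $q$ choose a
non-zero $\sigma\in H^0(V,q\LL)$. By the injectivity of (\ref{trace}), some
$\theta=\varphi(\sigma m_\alpha)$ is a non-zero section of
$\LL+(\kappa+v)H$. This divisor has negative degree on $C_0$, because
$m\eps/4\ge\kappa+v+1$. So $\theta$ vanishes on $C_0$. Now
\[ g\theta=\varphi(g^q\sigma m_\alpha), \]
and $g^q\sigma m_\alpha$ is a section of $\OO_V\big(q(l+\kappa+2v)\big)$.
For large $q$ it lifts to $\PP^N$. Applying $\widetilde\varphi$ to a lifting
gives a form of degree $l+2\kappa+2v\le31\,b\kappa/\eps$ whose restriction
to $V$ is $g\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charp}]
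Put $R=\lceil31\,bN/\eps\rceil$ and $D_i=DR^i$. Let $Z_i$ be the common
zero-locus of all the forms of degree $D_i$ that vanish on $C_0$, so that
$X\supseteq Z_0\supseteq Z_1\supseteq\cdots$. Suppose that $M$ is big on
every component of $Z_i$ containing $C_0$. Then by Lemma \ref{fedder}(ii)
none of these components lies in $Z_{i+1}$, and the largest dimension of a
component containing $C_0$ drops. But $M$ is not big on $C_0$. So for some
$i\le n-1$ there is a component $V\supseteq C_0$ of $Z_i$ on which $M$ is
not big.

Let $v=\dim V$. By Lemma \ref{bezout}, $\deg V\le\deg X\cdot D_i^{n-v}$. If
$v=1$, take $C=C_0$. Otherwise apply Theorem \ref{bdpp} to $V$, with
$\eps/2$ in place of $\eps$. Here $\mu(L|_V)\le t$, and
$k=ND_i+2v\le3ND_i$ by Lemma \ref{fedder}(i). In either case we obtain a
curve with $(L\cdot C)\le(\tau(L)+\eps)\deg C$ and
\[ \deg C\ \le\ \deg X\cdot\big(2^{24}N^4b^3DR^{n-1}/\eps^3\big)^{n-1}. \]
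Since $R\le32\,bN/\eps$, this gives the stated bound.
\end{proof}

\section{Curves computing the $s$-invariant}

We turn finally to ideal sheaves. Their blowings-up are usually very
singular, which is the reason for having allowed arbitrary singularities
above.

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $W$ be the blowing-up of $\JJ$, and put $s=s(\JJ)$ and $H'=dH-E$. Then
$H'$ is globally generated, $H+H'$ is ample, and $0\le s\le d$. The divisor
$H$ and $n+1$ general sections of $H'$ define a finite morphism
$W\to\PP^n\times\PP^n$, birational onto its image $Y$. Embed $Y$ in $\PP^N$,
$N=n^2+2n$, by the Segre map. Its hyperplane class is $H_Y=H+H'$, and its
degree is at most $\delta=(d+1)^n$. Hence $Y$ is cut out set-theoretically
in degree $\delta$. The class
\[ \xi\ =\ H'-(d-s)H \]
on $Y$ pulls back to $sH-E$. So it is nef and not ample, and $\xi\le H_Y$.

Put $\eps'=\eps/(d+2)$, and suppose that $C\subseteq Y$ is a curve with
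$(\xi\cdot C)\le\eps'(H_Y\cdot C)$. Since $H_Y=\xi+(d-s+1)H$, it follows
that $(H\cdot C)>0$ and $(\xi\cdot C)\le\eps\,(H\cdot C)$. Thus any curve
$\Gamma\subseteq W$ lying over $C$ satisfies the required inequality, and
its image in $\PP^n$ has degree at most $(H_Y\cdot C)$.

Over $\CC$ we find $C$ by Theorem \ref{main}. Replacing each of the two
coefficients $x$ of $a\xi$ by $\lfloor x\rfloor+1$ shows that $\beta=1$ is a
rounding constant. So $\Theta=N\delta+2n+1\le3n^2\delta$, and
\[ (H_Y\cdot C)\ \le\ \delta^{\,n}\big(36\,n^3(d+2)/\eps\big)^{n-1}. \]
In characteristic $p$ we apply Theorem \ref{charp} with $L=H'$ and $b=1$.
Here $L-\tau(L)H_Y=\xi/(d-s+1)$, so it suffices to use $\eps'/(d+1)$ in
place of $\eps$. The resulting bound is
\[
\delta^{\,n}\big(64\,N(d+1)(d+2)/\eps\big)^{(n+3)(n-1)}\ \le\ (28\,nd/\eps)^{4n^2},
\]
where we have used that $(n+3)(n-1)\le\frac43n^2$.
\end{proof}

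\begin{remark} \textbf{(Smooth subvarieties).}
Suppose that $\JJ$ is the ideal of a non-singular complex subvariety of
codimension $c$. Then $W$ is non-singular, $H+H'$ is very ample on it, and
$K_W=\big((c-1)d-n-1\big)H-(c-1)H'$. So case (b) of Theorem \ref{main}
applies to $W$ with $\kappa_0=nd$ and $\Theta\le4nd$. The bound in Theorem
\ref{thmC} then improves to
\[ (d+1)^n\big(48\,n^2d(d+2)/\eps\big)^{n-1}. \qed \]
\end{remark}

\begin{example} \textbf{(Exponential growth in $\mathbf n$).}
Let $f_1,\dots,f_{n-1}$ be general forms of degree $d\ge2$, cutting out a
non-singular curve $C_1\subset\PP^n$ of degree $d^{n-1}$. Let $g$ be a
general form of degree $2d$, and put $\JJ=(f_1,\dots,f_{n-1},g)$. This ideal
has finitely many zeroes, and its restriction to $C_1$ has colength
$2d\deg C_1$. Therefore $s(\JJ)=2d$. On any other curve $C$ some $f_i$ does
not vanish identically, so the colength of $\JJ$ on the normalization of $C$
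is at most $d\deg C$. Thus $C_1$ is the only curve that computes $s(\JJ)$ to
within $\eps$. The degree in Theorem \ref{thmC} must consequently be allowed
to grow exponentially with $n$, even for $\eps=1$. \qed
\end{example}

\end{document}
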